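# Every NP set has a short Diophantine definition

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the conjecture $\mathsf D=\mathsf{NP}$ of Adleman and Manders: every NP set is defined by one fixed polynomial equation whose unknowns have polynomially many digits. More strongly, every $\#\mathsf P$ function counts the solutions of a fixed quartic equation, all of whose solutions have polynomially many digits. The main tool is an explicit simultaneous approximation at many primes and at the real place, which converts Chinese-remainder data into positional digits.

## 1. Introduction

Let $\mathbb N=\{0,1,\dots\}$. Write $\ell(x)$ for the number of binary digits of $x\in\mathbb N$, with $\ell(0)=0$. The length of a tuple is the sum of the lengths of its entries. Throughout, $\log$ has base 2.

Adleman and Manders [AM75, AM76] defined $\mathsf D$ as the class of sets $A\subseteq\mathbb N^k$ for which there are integer polynomials $P,q$ with

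$$x\in A\iff \exists\, y_1,\dots,y_m<2^{q(\ell(x))}:\ P(x,y_1,\dots,y_m)=0 .$$

The $y_i$ range over $\mathbb N$, and neither $P$ nor $m$ depends on $x$. Clearly $\mathsf D\subseteq\mathsf{NP}$. They conjectured equality, which is the polynomial-time analogue of the Davis–Putnam–Robinson–Matiyasevich theorem.

### Previous results

The known Diophantine simulations of general computations use witnesses whose length is at least exponential in the running time. The following partial results are known.

- The graph of exponentiation is in $\mathsf D$ [AM76]. See also [Lip03].
- $\mathsf D$ contains an NP-complete set [MA78]. This does not settle the conjecture, because $\mathsf D$ was not known to be closed under polynomial-time reductions.
- One obtains all of NP by also allowing sharply bounded universal quantifiers [KH82] or a bitwise operation [JM84].
- Pollett [Pol03] showed that $\mathsf D=\mathsf{NP}$ would follow from the definability of logarithmic-time functions. Even $\mathsf{NLOGTIME}\subseteq\mathsf D$ is a conjecture there.
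- Knop [Kno12] showed that the hierarchy built on $\mathsf D$ interleaves with the polynomial hierarchy.

Two results from 2026 are related. OpenAI [OAI26] proved that every recursively enumerable set has a Diophantine representation with unique witnesses; see also [CO26]. That theorem does not give witnesses of polynomial length. Barros, Cadilhac and Pérez [BCP26] proved that existential Presburger arithmetic with divisibility is NEXP-complete. Their formulas encode long computations, but the number of unknowns grows with the input.

### New results

**Theorem 1.** A function $f:\mathbb N^k\to\mathbb N$ is in $\#\mathsf P$ if and only if there are constants $m,c$ and an integer polynomial $P$ of degree at most 4 such that, for every $x\in\mathbb N^k$:

1. $f(x)=\#\{y\in\mathbb N^m: P(x,y)=0\}$;
2. every $y\in\mathbb N^m$ with $P(x,y)=0$ satisfies $\ell(y)\le(\ell(x)+2)^c$.

The NP sets are the supports of $\#\mathsf P$ functions, so the conjecture follows.

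**Corollary 2.** $\mathsf D=\mathsf{NP}$. Moreover, the equation can be chosen so that the bound on the unknowns holds automatically. For sets in $\mathsf P$, it can also be chosen to have at most one solution for each input.

We also obtain a quantitative strengthening of the theorem of [OAI26].

**Theorem 3.** For every nondeterministic Turing machine there are an integer polynomial $P$ and a constant $c$ with the following property. For each input $x$, the solutions of $P(x,y)=0$ over $\mathbb N$ are in bijection with the accepting computations on $x$. A computation with $T$ steps corresponds to a solution of length at most $(\ell(x)+T+2)^c$.

### The idea

Bodirsky and Fehm [BF25, §6] use the approximation theorem to show that conditions at several primes and at the real place can be imposed independently on the same rational unknowns. They use this independence to split a problem into separate local problems. A similar independence appears in our construction, which moves information from the primes to the real place.

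Suppose that for each prime $p\in(N,2N]$ we have $w_p\in\mathbb Z[1/p]$ whose real value is very close to $B^{p-N-1}/2^t$. Suppose also that $w$ is a rational number with $w-w_p$ integral at $p$ for all these primes. Let the integer $e$ be $p$-adically close to 1 for $p$ in a set $S$ of these primes, and close to 0 at every other prime dividing the denominator of $w$. Then

$$ew\equiv\sum_{p\in S}w_p\pmod{\mathbb Z}.$$

So one multiplication and one fractional part write the set $S$ as a string of digits in base $B$.

Encoding many bits in one quadratic congruence, with weights supplied by the Chinese remainder theorem, is due to Manders and Adleman [MA78] and is also used in [BCP26]. In those papers the weights are produced by an algorithm or by a formula of growing size. Our task is to define $w$ with a *fixed* number of unknowns of polynomial length.

We do this in Section 4. It requires binomial coefficients $\binom zm$ with $z$ exponentially large. Section 3 obtains these from the 2-adic logarithm, using a number that is 2-adically prescribed and large in the real sense. Sections 5 and 6 deduce the theorems.

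## 2. Short functions

We write inputs as $(n;x)$, where $n$ and $x$ are tuples of natural numbers. The arguments before the semicolon are *unary*: the size of the input is $2+\sum n_i+\ell(x)$. If there is no semicolon, no argument is unary. "Polynomial" means bounded by a polynomial in this size.

**Definition.** A function $f$ with domain $\Omega$ and values in $\mathbb N^r$ is *short* if there is a fixed finite system of integer polynomial equations in $(n,x,y,v)$ such that, for every $(n;x)\in\Omega$:

- the system has exactly one solution $(y,v)$ over $\mathbb N$;
- this solution has $y=f(n;x)$;
- this solution has polynomial length.

Nothing is required outside $\Omega$.

A *program* is a fixed finite list of instructions, without loops. Each instruction *guesses* a natural number, *calls* a short function on earlier values, or *requires* a polynomial equation among earlier values. A run stops if a requirement fails.

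**Lemma 4.** Suppose that, for every input in $\Omega$:

1. no run calls a function outside its domain;
2. exactly one run reaches the end;
3. in that run, the guesses have polynomial length and the unary arguments of calls have polynomial value.

Then any fixed tuple of values from that run is a short function of the input.

*Proof.* Conjoin the requirements with the systems for the calls, using fresh unknowns for each call. By induction along the list, the solutions of this system correspond bijectively to the runs that reach the end. The length bound follows because a fixed composition of polynomials is a polynomial. ∎

We use Lemma 4 without further mention. Here are the basic operations.

- We require $a\le b$ by guessing $s$ with $a+s=b$.
- Quotient and remainder are short, so we can require congruences.
- For $b\ge1$, the number $\gcd(a,b)$ is short. Guess $g,a',b',u$ with $a=ga'$, $b=gb'$, $u<b'$ and $a'u\equiv1\pmod{b'}$.

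Every rational number has a unique code $(a-b)/c$ with $a,b,c\in\mathbb N$, $ab=0$, $c\ge1$ and $\gcd(a+b,c)=1$. We may therefore guess, compare and compute with rationals and signed integers. Field operations, absolute value, maximum, minimum, floor, ceiling and the fractional part $\{\cdot\}$ are short. So is the residue modulo $m$ of a rational whose denominator is prime to $m$.

The next two lemmas follow the method of [OAI26], as presented in [CO26]: elliptic heights give a growth function, which excludes unwanted solutions of Pell equations. The Pell quotient is classical [MR75, Mat93]. We give proofs because we need the length bounds.

**Lemma 5.** There are a short function $\sigma$, defined for $x\ge2$, and a constant $C$ such that

$$2(\log x)^2\le\log\sigma(x)\le C(\log x)^2 .$$

*Proof.* The rational points of the elliptic curve $Y^2+Y=X^3-X$ form an infinite cyclic group generated by $G=(0,0)$ [Cre97, curve 37A1]. For $n\neq0$, write the first coordinate of $nG$ as $a/b$ in lowest terms and put $W_n=\max(|a|,|b|)$. Put $W_0=1$. By the theory of the canonical height [Sil09, VIII.9.3], there are $\kappa,\gamma>0$ with

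$$|\log W_n-\kappa n^2|\le\gamma\qquad(n\in\mathbb Z).$$

Fix an integer $d>2\gamma/\kappa$ and put $\rho_n=W_{n+d}/W_n$. Then $|\log\rho_n-\kappa(2nd+d^2)|\le2\gamma$, so $(\rho_n)_{n\in\mathbb Z}$ is strictly increasing and unbounded. Fix an integer $x_0\ge\rho_{d+2}$. For each $x\ge2$, exactly one $n\in\mathbb Z$ satisfies

$$\rho_n\le x+x_0<\rho_{n+1}.\tag{1}$$

For this $n$ we have $n\ge d+2$ and $n=\Theta(\log x)$.

Guess an affine rational point $Q$ other than $\pm G,\pm dG,\pm(d+1)G$. Compute $Q+G$, $Q+dG$ and $Q+(d+1)G$ by the chord formula. If $Q=nG$, these points give $\rho_n$ and $\rho_{n+1}$, and we require (1). This determines $Q$. Its code has length $O((\log x)^2)$, and $\log(2W_n)=\Theta((\log x)^2)$. Let $\sigma(x)$ be a sufficiently large fixed power of $2W_n$. ∎

**Lemma 6.** The functions $(n;a)\mapsto a^n$, for $a\in\mathbb Z$, and $x\mapsto\ell(x)$ are short.

*Proof.* For $A\ge3$ define $u_j=u_j(A)$ by $u_0=0$, $u_1=1$ and $u_{j+1}=Au_j-u_{j-1}$. The solutions of

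$$v^2-Auv+u^2=1,\qquad 0\le u<v,\tag{2}$$

are exactly the pairs $(u_j,u_{j+1})$ with $j\ge0$ [Mat93, Ch. 2]. Induction gives

$$u_j\equiv j\pmod{A-2},\qquad (A-1)^j\le u_{j+1}\le A^j .$$

Fix an integer $K\ge8$ such that $A-2>1+C(\log A)^2$ for all $A\ge K$.

First let $a\ge2$. Guess $c$ and put $A=K(a+n+c)^2$. For each $A'\in\{A,aA\}$, guess a solution of (2) with parameter $A'$, and require $v\le\sigma(A)$ and $v\equiv n+1\pmod{A'-2}$.

If $v=u_{j+1}(A')$, then $2^j\le\sigma(A)$, so $j+1<A-2$. Also $n+1<A-2$. Hence $j=n$, and we have obtained $r=u_{n+1}(aA)/u_{n+1}(A)$. The bounds on $u_{n+1}$ give

$$1-n/A\le r/a^n\le1+2n/A .$$

Require $|r-c|<1/2$. Then $a^n\le2r<2c+1$, so $|r-a^n|\le 2n(2c+1)/A<1/2$. Thus $c=a^n$.

Conversely, $c=a^n$ satisfies $|r-c|<1/2$ by the same estimate. In this case $n\le\log A$, so $u_{n+1}(A')\le A^{2\log A}\le\sigma(A)$. Hence exactly one run succeeds, and its values have polynomial length.

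For arbitrary $a\in\mathbb Z$, put $M=2(a^2+2)^{n+1}$. Then $a^n$ is the residue of $(a+M)^n$ modulo $M$ of least absolute value. Finally, $\ell(x)$ is the unique $s$ with $2^s\le2x+1<2^{s+1}$. ∎

## 3. The 2-adic logarithm and large binomial coefficients

The usual definition of $\binom zm$ reads a digit of $(1+X)^z$. That number is exponentially long when $z$ is given in binary. We will define only its residue modulo a power of 2.

We use the classical Padé approximants to the logarithm. Put

$$a_n(T)=\sum_{k=0}^n\binom nk\binom{n+k}{n}T^{n-k}.$$

In $\mathbb Q[[T]]$, write

$$a_n(T)\ln(1+T)=b_n(T)+r_n(T),$$

where $b_n$ consists of the terms of degree at most $n$. Note that $b_n(0)=0$ and $n!\,b_n\in\mathbb Z[T]$.

**Lemma 7.** For $n\ge1$, we have $a_{n-1}b_n-a_nb_{n-1}=\frac2nT^{2n-1}$.

*Proof.* Let $\pi(k)=(k+1)\cdots(k+n)/n!$. For $j\ge1$, the coefficient of $T^{n+j}$ in $r_n$ is

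$$(-1)^{j-1}\sum_{k=0}^n(-1)^k\binom nk\frac{\pi(k)}{k+j}
=(-1)^{j-1}\pi(-j)\int_0^1s^{j-1}(1-s)^n\,ds .$$

The equality holds because $(\pi(k)-\pi(-j))/(k+j)$ is a polynomial in $k$ of degree less than $n$, so its $n$-th finite difference vanishes. Now $\pi(-j)=0$ for $1\le j\le n$, and $\pi(-n-1)=(-1)^n$. Hence, for all $n\ge 0$,

$$r_n=\frac{n!^2}{(2n+1)!}T^{2n+1}+O(T^{2n+2}).$$

The polynomial $a_{n-1}b_n-a_nb_{n-1}$ has degree at most $2n-1$ and equals $a_nr_{n-1}-a_{n-1}r_n$. It is therefore

$$\binom{2n}n\frac{(n-1)!^2}{(2n-1)!}T^{2n-1}=\frac2nT^{2n-1}.\qquad∎$$

Let $\Lambda$ be the 2-adic logarithm, given by the series for $\ln$. It is a group isomorphism $1+4\mathbb Z_2\to4\mathbb Z_2$, and it maps $1+2^t\mathbb Z_2$ onto $2^t\mathbb Z_2$ for $t\ge2$. Write $v_2$ for the 2-adic valuation.

**Proposition 8.** The function $(t;a)\mapsto\Lambda(a)\bmod2^t$, for $t\ge2$ and $a\in\mathbb N$ with $a\equiv1\pmod4$, is short.

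*Proof.* Put

$$n=2^{\ell(t)},\qquad H=2^{5n^2},\qquad u=a-1+4H^6 .$$

Then $t<n\le2t$ and $4\mid u$. The number $1+u$ is 2-adically close to $a$, so that $\Lambda(1+u)\equiv\Lambda(a)\pmod{2^t}$. At the real place we have $u>2H^6$.

*Step 1: the denominators.* The number $a_m(u)$ is the coefficient of $Y^m$ in $(1+Y)^m(1+u+Y)^m$. The coefficients of this polynomial are nonnegative and sum to $(2u+4)^m$. For $m\le n$, we can therefore substitute $Y=(2u+5)^n$ and read off $a_m(u)$ as a digit in base $Y$. Compute $\alpha=a_n(u)$ and $\alpha'=a_{n-1}(u)$ in this way.

*Step 2: the numerators.* Guess rationals $\theta,\theta'$ with denominators at most $H$, and require

$$|\theta|\le Hu^{n-1},\qquad \alpha'\theta-\alpha\theta'=\tfrac2nu^{2n-2}.\tag{3}$$

The pair $\theta=b_n(u)/u$, $\theta'=b_{n-1}(u)/u$ is a solution. Indeed, the equation is Lemma 7, and both denominators divide $n!\le H$. Each coefficient of $b_n$ has absolute value at most $a_n(1)\le8^n$, and $n8^n\le H$. This solution has polynomial length.

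To prove uniqueness, let $g=\gcd(\alpha,\alpha')$. Multiplying the equation for the known solution by $n!$ shows that $g\mid2(n-1)!\,u^{2n-2}$. Since $\alpha\equiv\binom{2n}n\pmod u$, we have $\gcd(\alpha,u)\le4^n$. Thus

$$g\le2(n-1)!\,4^{n(2n-2)}\le H .$$

Let $(\delta,\delta')$ be the difference of two solutions, and let $\Delta\le H^4$ be a common denominator of $\delta$ and $\delta'$. From $\alpha'\Delta\delta=\alpha\Delta\delta'$ we see that $\alpha/g$ divides $\Delta\delta$. But

$$|\Delta\delta|\le2H^5u^{n-1}<u^n/H\le\alpha/g .$$

Hence $\delta=0$, and then $\delta'=0$.

*Step 3: the 2-adic error.* In $\mathbb Q_2$ we have $\alpha\Lambda(1+u)-u\theta=r_n(u)$. The term of degree $k>n$ in $r_n(u)$ has valuation at least $2k-\log k\ge n+1$. Since $n$ is a power of 2, we have $\alpha\equiv\binom{2n}n\equiv2\pmod4$, so $v_2(\alpha)=1$. Therefore

$$\Lambda(1+u)-u\theta/\alpha\in2^n\mathbb Z_2 .$$

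In particular, $u\theta/\alpha$ has odd denominator. Output its residue modulo $2^t$. ∎

**Proposition 9.** For $z,b\in\mathbb N$, the following functions are short:

$$(m;z,b)\mapsto E_m(z,b):=\sum_{i=0}^m\binom zib^i,\qquad (m;z)\mapsto\binom zm,\qquad (m;\,)\mapsto m!\,.$$

*Proof.* Let $X$ be the least power of 2 exceeding $2+b+(2+z+zb)^m$, so that $X\ge4$. Define $t$ by $2^t=X^{m+1}$; it has polynomial value. Guess $y<2^t$ with $y\equiv1\pmod4$, and require

$$\Lambda(y)\equiv z\,\Lambda(1+X)\pmod{2^t}.$$

The unique solution is $y=(1+X)^z\bmod X^{m+1}$. Since $\binom zi<X$ for $i\le m$, this equals $E_m(z,X)$. Also $E_m(z,b)<X-b$. Hence

$$\binom zm=\lfloor y/X^m\rfloor,\qquad E_m(z,b)=y\bmod(X-b).$$

For the factorial we use Julia Robinson's formula [Rob52]. With $r=(m+2)^{m+2}$,

$$m!\le \frac{r^m}{\binom rm}=\frac{m!}{\prod_{i<m}(1-i/r)}\le m!\Big(1+\frac{m^2}r\Big)<m!+1 .\qquad∎$$

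## 4. From primes to digits

Let $N,B\ge2$. Put

$$t=\ell(B^N),\qquad k=2Nt,\qquad \varphi(X)=\frac{1-(1-2X)^k}{2}\in\mathbb Z[X].$$

Both $t$ and $k$ are polynomial in the size of $(N;B)$. For $0\le j<N$, let

$$n_j=N+1+j,\qquad w_j=B^j\varphi(1/n_j)^t,\qquad w=\sum_{j<N}w_j .$$

The next lemma is the explicit approximation we need. Part (a) controls $w_j$ at the primes, and part (b) controls it at the real place.

**Lemma 10.**

(a) $n_j^{kt}w_j\in\mathbb Z$ for every $j$.

(b) Each $w_j$ is positive, $w<1$, and for every $J\subseteq\{0,\dots,N-1\}$,

$$\Big\lceil2^t\sum_{j\in J}w_j\Big\rceil=\sum_{j\in J}B^j .$$

*Proof.* Part (a) holds because $\varphi^t$ is an integer polynomial of degree $kt$.

For (b), write $2^tw_j=B^j(1-\delta_j)^t$ with $\delta_j=(1-2/n_j)^k$. Then $0<\delta_j\le(1-1/N)^{2Nt}\le4^{-t}$. Thus $w_j>0$ and

$$0\le B^j-2^tw_j\le t4^{-t}B^j .$$

Since $\sum_{j<N}B^j<2^t$, we get $w<1$, and the errors sum to less than $t2^{-t}<1$. ∎

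Although $w$ is a sum of $N$ terms, a fixed number of unknowns suffices to define it.

**Proposition 11.** The function $(N;B)\mapsto w$ is short.

*Proof.* We first interpolate the summands by an integer polynomial. Put

$$F(z)=z(z-1)\cdots(z-N+1)=N!\binom zN,\qquad U=\frac{(2N)!}{N!}=(-1)^NF(-N-1).$$

Then

$$q(z)=\frac{U-(-1)^NF(z)}{z+N+1}$$

lies in $\mathbb Z[z]$, and $q(j)=U/n_j$ for $0\le j<N$. The polynomial $N!\,E_N(z,B-1)$ also lies in $\mathbb Z[z]$, and its value at such a $j$ is $N!\,B^j$. Define

$$h(z)=N!\,E_N(z,B-1)\left(\frac{U^k-(U-2q(z))^k}{2}\right)^{t}\in\mathbb Z[z],\qquad R=N!\,U^{kt}.$$

Then $h(j)=Rw_j$ for $0\le j<N$. In particular, $h(j)>0$ and $\sum_{j<N}h(j)<R$.

Put $Z=N(R+1)$, so that $Z-j>NR$ for $j<N$. By Lemma 6 and Proposition 9, the numbers $R$, $Z$, $h(Z)$, $Y=F(Z)$ and $F(Z+Y)$ are short functions of $(N;B)$. Consider

$$\eta=\frac{F'(Z)}{F(Z)}=\sum_{j<N}\frac1{Z-j}\in(0,1).$$

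Taylor's formula gives $F(Z+Y)\equiv Y+YF'(Z)\pmod{Y^2}$. Hence

$$\eta=\left\{\frac{F(Z+Y)-Y}{Y^2}\right\},$$

so $\eta$ is short too.

Since $h(Z)\equiv h(j)\pmod{Z-j}$, the number $h(Z)\eta$ differs by an integer from $\sum_{j<N}h(j)/(Z-j)$. This sum lies in $(0,1)$, so it equals $\{h(Z)\eta\}$. Multiplying by $Z$ gives

$$Z\{h(Z)\eta\}=\sum_{j<N}h(j)+\sum_{j<N}\frac{j\,h(j)}{Z-j}.$$

The last sum lies in $[0,1)$. Therefore $w=\lfloor Z\{h(Z)\eta\}\rfloor/R$. ∎

Let $\Pi_N$ be the product of the primes in $(N,2N]$. Each of these primes divides $(2N)!$ exactly once, and every prime has exponent less than $2N$ in $(2N)!$. So

$$\Pi_N=\frac{(2N)!}{\gcd\big((2N)!,\,N!^{2N}\big)},$$

which is short for unary $N$. Sets of primes in $(N,2N]$ correspond to positive divisors $s$ of $\Pi_N$. Below, $p$ and $p'$ denote primes.

**Proposition 12.** For $N,B\ge2$ and $s\mid\Pi_N$, the function

$$\Phi(N;s,B)=\sum_{p\mid s}B^{p-N-1}$$

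is short.

*Proof.* Put $M=(2N)!^{kt}$. Guess $e<M$ and require

$$M\mid e(e-1),\qquad s\mid e-1,\qquad \frac{(2N)!}{s}\ \Big|\ e .$$

Modulo the full power of $p$ in $M$, these conditions say that $e\equiv1$ if $p\mid s$ and $e\equiv0$ otherwise. By the Chinese remainder theorem, exactly one $e$ satisfies them.

If $n_j$ is a prime dividing $s$, then $n_j^{kt}\mid e-1$. Otherwise $n_j$ is coprime to $s$, because its proper divisors are at most $N$. In that case $n_j^{kt}\mid e$, since $n_j^{kt}\mid M$. By Lemma 10(a),

$$ew\equiv\sum_{p\mid s}w_{p-N-1}\pmod{\mathbb Z}.$$

Lemma 10(b) now gives $\Phi(N;s,B)=\lceil2^t\{ew\}\rceil$. ∎

## 5. Arbitrary digit strings

Proposition 12 produces digits only at positions indexed by primes. To fill every position, we group the primes into blocks. We use the following consequence of Ingham's theorem [Ing37]: for all sufficiently large $y$, the interval $(y,y+y^{2/3}]$ contains a prime.

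For $x=\sum x_i2^i$ with $x_i\in\{0,1\}$, write $\langle x\rangle_Y=\sum x_iY^i$.

**Proposition 13.** The function $(x,Y)\mapsto\langle x\rangle_Y$, for $Y\ge1$, is short.

*Proof.* Put $L=L_0+\ell(x)$, $h=L^3$ and $N=L^4$, where $L_0\ge4$ is a large constant. Split $(N,2N]$ into $L$ consecutive blocks of length $h$. Since $(2N)^{2/3}\le h$, every block contains a prime.

Write each prime in $(N,2N]$ as $p=N+1+i_ph+r_p$, with $0\le i_p<L$ and $0\le r_p<h$. For $s\mid\Pi_N$, define

$$G_s(X,Y)=\sum_{p\mid s}X^{r_p}Y^{i_p},\qquad G_s^*(X,Y)=\sum_{p\mid s}X^{h-1-r_p}Y^{L-1-i_p}.$$

*Step 1: both are short functions of $(L;s,X,Y)$ for $X,Y\ge1$.* For $B\ge2$ we have

$$G_s(B,B^h)=\Phi(N;s,B),\qquad G^*_s(B,B^h)=B^{N-1}\Phi(N;s,B^N)\bmod(B^{N+1}-1).$$

The second identity holds because $B^N$ is inverse to $B$ modulo $B^{N+1}-1$, and the left side is less than $B^N$.

Let $G$ be $G_s$ or $G_s^*$. Put $R=NX^hY^L$ and $B=R+X+Y+1$. Then

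$$G(B,Y)\le B^{h-1}R<B^h-Y,\qquad G(X,Y)\le R<B-X .$$

Therefore

$$G(X,Y)=\big(G(B,B^h)\bmod(B^h-Y)\big)\bmod(B-X).$$

*Step 2: selecting the first prime of a block.* Call $s$ *reduced* if every prime dividing $s$ is the least prime in its block. Put $X=N^2+1$ and $d=h-1+2h(L-1)$. Compute

$$V=G_s(X,X^{2h})\,G^*_{\Pi_N}(X,X^{2h})=\sum_{p\mid s}\ \sum_{p'\mid\Pi_N}X^{\,d+2h(i_p-i_{p'})+r_p-r_{p'}}.$$

There are at most $N^2$ terms, so no carries occur in base $X$. An exponent lies in $[d+1,d+h-1]$ exactly when $i_p=i_{p'}$ and $r_p>r_{p'}$. Hence $s$ is reduced if and only if

$$\lfloor V/X^{d+1}\rfloor\equiv0\pmod{X^{h-1}}.\tag{4}$$

*Step 3: the program.* Guess $s\mid\Pi_N$, and require (4) and $G_s(1,2)=x$. Reduced divisors correspond bijectively to sets of blocks, and $x<2^L$. So exactly one $s$ passes, namely the one that uses block $i$ precisely when $x_i=1$. Output $G_s(1,Y)=\langle x\rangle_Y$. ∎

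**Corollary 14.** Bitwise conjunction $(x,y)\mapsto x\wedge y$ is short.

*Proof.* Guess $u,v$ with $\langle x\rangle_4+\langle y\rangle_4=\langle u\rangle_4+2\langle v\rangle_4$. Neither side has carries in base 4, so this says that $x_i+y_i=u_i+2v_i$ for every $i$. The solution is unique and has $v=x\wedge y$. ∎

## 6. Proofs of the theorems

It remains to simulate computations with bitwise operations, in the spirit of [JM84].

**Proposition 15.** The characteristic function of every polynomial-time predicate on $\mathbb N^k$ is short.

*Proof.* By Cantor pairing, we may assume that the input is a single number $z$. Take a deterministic one-tape machine that decides the predicate within $\tau=(\ell(z)+2)^c$ steps, for an integer $c\ge1$. The input is written with its least significant digit first, and the head starts on the blank immediately to its left.

Let $\Gamma$ consist of the tape symbols and the pairs (state, tape symbol), and let $\square$ be the blank. A fixed map $\delta:\Gamma^3\to\Gamma$ gives the next content of a cell from the current contents of that cell and its two neighbours. Halting configurations repeat, and $\delta(\square,\square,\square)=\square$.

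Put $W=2\tau+5$. Use the cells $0,\dots,W-1$, with the head starting at cell $\tau+2$. The first two and last two cells contain $\square$ at all times $0,\dots,\tau$. Concatenate these $\tau+1$ configurations into a word $\omega_0\omega_1\cdots\omega_{(\tau+1)W-1}$. With $J=\tau W-1$, we have

$$\omega_{j+W+1}=\delta(\omega_j,\omega_{j+1},\omega_{j+2})\qquad(0\le j<J).\tag{5}$$

This also holds across the boundaries between configurations, where all four symbols are blank.

For $d\in\Gamma$, let $I_d$ be the sum of $2^j$ over all $j\le W$ with $\omega_j=d$. These numbers are short functions of $z$:

- $I_1=2^{\tau+3}z$ and $I_0=2^{\tau+3}(2^{\ell(z)}-1-z)$;
- $I_d=2^{\tau+2}$ when $d$ is the initial head symbol;
- $I_\square$ is $2^{W+1}-1$ minus these three numbers;
- all other $I_d$ are zero.

Guess numbers $X_d$ for $d\in\Gamma$, and require, for each $d$,

$$X_d=I_d+2^{W+1}\sum_{\delta(a,b,b')=d}\Big(X_a\wedge\lfloor X_b/2\rfloor\wedge\lfloor X_{b'}/4\rfloor\wedge(2^J-1)\Big).\tag{6}$$

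Since $\Gamma$ is fixed, this takes a fixed number of instructions. By (5), the numbers $X_d=\sum_{\omega_j=d}2^j$ satisfy (6), and they have polynomial length.

There is no other solution. Equation (6) determines every $X_d$ modulo $2^{W+1}$. For $m\ge W+1$, its right side modulo $2^{m+1}$ depends only on the unknowns modulo $2^{m-W+2}$, and $m-W+2\le m$. By induction, the $X_d$ are determined modulo every power of 2.

Output $\min(1,\sum X_d)$, where the sum runs over the symbols $d$ that contain an accepting state. ∎

**Proof of Theorem 1.** Conditions 1 and 2 imply $f\in\#\mathsf P$, since one can guess $y$ and evaluate $P$.

Conversely, let $f\in\#\mathsf P$. There is a polynomial-time predicate $\mathcal R$ such that

$$f(x)=\#\{v\in\mathbb N:\mathcal R(x,v)\},$$

and $\mathcal R(x,v)$ implies that $\ell(v)$ is polynomial in $\ell(x)$. Take the system given by Proposition 15 for $\mathcal R$, set its output equal to 1, and treat $v$ as an unknown. For each $v$, this system has exactly one solution if $\mathcal R(x,v)$ holds and none otherwise. Thus it has exactly $f(x)$ solutions, all of length polynomial in $\ell(x)$.

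Move terms so that both sides of each equation have nonnegative coefficients. Introduce a new unknown for each intermediate sum and product. The new unknowns are uniquely determined and have polynomial length, and all equations now have degree at most 2. Let $P$ be the sum of the squares of the differences of their two sides. ∎

**Proof of Corollary 2.** Apply Theorem 1 to the function that counts the certificates of an NP set. For a set in $\mathsf P$, apply it to the characteristic function. ∎

**Proof of Theorem 3.** Code each computation canonically by its list of configurations and transitions. A computation with $T$ steps on input $x$ then has a code of length polynomial in $\ell(x)+T$. The predicate "$v$ is the code of an accepting computation on $x$" is decidable in polynomial time. Apply Proposition 15, set the output equal to 1, treat $v$ as an unknown, and sum squares as above. ∎
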